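\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathfrak n}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Compact homogeneous spaces in nilpotent Lie groups]
{Every compact homogeneous space is totally geodesic in a nilpotent Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian manifold embeds totally geodesically in a homogeneous space diffeomorphic to Euclidean space if and only if it is homogeneous, and that the ambient space can always be a nilpotent Lie group of step at most four. We also show that every closed manifold occurs as a minimal submanifold of such a group. The case of the circle is Wheeler's solution of a problem of B\"ohm and Lafuente. The case of higher-dimensional spheres answers a question of Cheeger, Haslhofer and Naber on harmonic spheres in nilmanifolds.
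\end{abstract}

\maketitle

\section{Introduction}

Can a homogeneous Riemannian manifold diffeomorphic to $\R^n$ contain a closed geodesic? This question of B\"ohm and Lafuente \cite[Section~8]{BL} was settled by Wheeler \cite{Wheeler}, who found one in a six-dimensional nilpotent Lie group. A closed geodesic is the simplest compact totally geodesic submanifold, and also the simplest compact minimal one. The underlying problem is therefore to decide which compact geometries a homogeneous Euclidean space can contain. Its next case had already come up in the regularity theory of harmonic map flow: Cheeger, Haslhofer and Naber \cite{CHN} asked whether a nilmanifold with a left-invariant metric can admit a harmonic $2$-sphere, and what can be said about harmonic spheres of other dimensions.

Apart from Wheeler's example, the results we know of are obstructions. Berichon \cite{Berichon} obtained nonexistence results for closed geodesics in simply connected two-step nilpotent groups. Le Donne and Paddeu \cite{LP} excluded normal geodesic loops in sub-Finsler Carnot groups. Harmonic $2$-spheres are excluded in \cite{CHN} for three-dimensional infranilmanifolds and solvmanifolds. Totally geodesic submanifolds of nilpotent groups have been studied mainly in step two and among subgroups; see \cite{Eberlein,CHGN}.

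We show that from step four on, the only restriction on a compact totally geodesic submanifold is the classical one, that it be homogeneous. All manifolds below are connected and of positive dimension.

\begin{theorem}\label{thm:tg}
For a closed Riemannian manifold $(\Sigma,g)$ the following are equivalent.
\begin{enumerate}
\item[(i)] $(\Sigma,g)$ is homogeneous.
\item[(ii)] $(\Sigma,g)$ is isometric to a totally geodesic submanifold of a homogeneous Riemannian manifold diffeomorphic to a Euclidean space.
\item[(iii)] $(\Sigma,g)$ is isometric to an embedded totally geodesic submanifold of a simply connected nilpotent Lie group of step at most four with a left-invariant metric.
\end{enumerate}
\end{theorem}

The homogeneous metric in (i) is arbitrary. Thus the geodesic flow of every compact homogeneous space, integrable or not, is the restriction of the geodesic flow of a simply connected nilpotent group to a compact invariant set. For minimal submanifolds there is no topological restriction at all.

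\begin{theorem}\label{thm:min}
Let $\Sigma$ be a closed smooth manifold of dimension at least two. For a $C^\infty$-dense set of Riemannian metrics $g$, the manifold $(\Sigma,g)$ is isometric to an embedded minimal submanifold of a simply connected nilpotent Lie group of step at most four with a left-invariant metric.
\end{theorem}

The groups we construct have lattices, which answers the question from \cite{CHN}.

\begin{corollary}\label{cor:nil}
In Theorems~\ref{thm:tg}(iii) and~\ref{thm:min} the group $N$ may be replaced by a compact nilmanifold $\Gamma\backslash N$. For every $n\geq1$ there is a compact nilmanifold of dimension $(n+1)(n+2)$, with a left-invariant metric, that contains a totally geodesic round $n$-sphere. In particular it admits a harmonic $n$-sphere.
\end{corollary}

A negative answer to the question of B\"ohm and Lafuente would have shown that the injectivity radius of a homogeneous Euclidean space equals its conjugate radius. We add the observation that the two still agree up to a factor of two, in every dimension. The main step is close to a theorem of Le Brigant, Lichtenfelz and Preston \cite{LLP}, by which closed nonhomogeneous geodesics in Lie groups have conjugate points.

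\begin{proposition}\label{prop:inj}
If $M$ is homogeneous and diffeomorphic to $\R^n$, then its injectivity radius is at least half its conjugate radius. In particular, $\sec_M\leq1$ implies $\operatorname{inj}M\geq\pi/2$.
\end{proposition}

Section~\ref{sec:search} reduces the embedding problem to linear algebra and solves it for round spheres. Section~\ref{sec:construction} contains the general construction, from which the two theorems and the corollary are deduced in Section~\ref{sec:embeddings}. Proposition~\ref{prop:inj} is proved in Section~\ref{sec:inj}.

\section{Searching for compact submanifolds in nilpotent groups}\label{sec:search}

Let $\Sigma$ be a submanifold of a homogeneous Riemannian manifold, with induced metric $g$ and second fundamental form $\mathrm{II}$. Split an ambient Killing field along $\Sigma$ as $X=X^\top+X^\perp$. Then
\begin{equation}\label{eq:II}
  (\mathcal L_{X^\top}g)(v,w)=2\ip{\mathrm{II}(v,w),X^\perp}.
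\end{equation}
Consider a family of Killing fields spanning every ambient tangent space, such as the right-invariant fields of a Lie group with a left-invariant metric. By \eqref{eq:II}, $\Sigma$ is totally geodesic exactly when all the $X^\top$ are Killing, and minimal exactly when all the $X^\top$ are divergence free. In the first case the $X^\top$ span $T\Sigma$, so a closed $\Sigma$ is homogeneous. This is the well-known implication (ii)$\Rightarrow$(i) of Theorem~\ref{thm:tg}. The implication (iii)$\Rightarrow$(ii) is clear.

We will prescribe the fields $X^\top$ in advance. As in \cite{Wheeler}, we choose the group and the map first, and solve a linear problem for the metric last.

Fix a closed manifold $\Sigma$ and a finite-dimensional space $\cK$ of $1$-forms on it. A \emph{triple} $T=(\n,\phi,\mu)$ consists of a nilpotent Lie algebra $\n$, a smooth map $\phi\colon\Sigma\to N$ into the simply connected group of $\n$, and an $\n^*$-valued $1$-form $\mu$ whose components lie in $\cK$. Its \emph{velocity} and \emph{momentum} are
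\[
  \theta=\phi^{-1}d\phi,\qquad p(v)=\mu(v)\circ\Ad(\phi(x))\quad(v\in T_x\Sigma).
\]
The \emph{span} $S(T)$ is the real vector space of $1$-forms spanned by the components of $\theta$ and $p$. The \emph{kernel} of $T$ is
\[
  k_T(v,w)=p(v)\bigl(\theta(w)\bigr),\qquad v\in T_x\Sigma,\quad w\in T_{x'}\Sigma .
\]
The points $x$ and $x'$ are independent, so $k_T\in S(T)\otimes S(T)$. Tensor products of spaces of functions or forms are always taken over $\R$, with the first factor evaluated at $x$ and the second at $x'$.

\begin{lemma}\label{lem:linear}
Suppose that $k_T=\sum_i\alpha_i\otimes\alpha_i$ for finitely many $1$-forms $\alpha_i$ whose real span contains $S(T)$. Then $N$ has a left-invariant metric that pulls back under $\phi$ to $\sum_i\alpha_i^2$, and for which $\ip{\hat X,d\phi(\cdot)}\in\cK$ for every right-invariant vector field $\hat X$.
\end{lemma}

\begin{proof}
The tensor $k_T$ is positive definite on the dual of the span of the $\alpha_i$, so we may assume that the $\alpha_i$ are linearly independent. Write $\theta=\sum\alpha_iX_i$ and $p=\sum\alpha_i\lambda_i$ with $X_i\in\n$ and $\lambda_i\in\n^*$. The hypothesis says that $\lambda_i(X_j)=\delta_{ij}$. Choose an inner product on $\n$ for which the $X_i$ are orthonormal and orthogonal to $\bigcap_i\ker\lambda_i$. Then $\ip{\theta(v),\cdot\,}=p(v)$, which gives the first assertion. If $\hat X$ is the right-invariant extension of $X\in\n$, then
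\[
  \ip{\hat X,d\phi(v)}=\ip{\Ad(\phi(x))^{-1}X,\theta(v)}=\mu(v)(X).\qedhere
\]
\end{proof}

Round spheres can be treated by hand. Give $\R^{n+1}\oplus\mathfrak{so}(n+1)$ the Lie bracket extending that of $\mathfrak{so}(n+1)$ by $[A,\eta]=A\eta$ and $[\eta,\zeta]=\eta\wedge\zeta$, where $(\eta\wedge\zeta)x=\ip{\eta,x}\zeta-\ip{\zeta,x}\eta$. Normalize the inner product on $\mathfrak{so}(n+1)$ by $\ip{A,x\wedge v}=\ip{Ax,v}$. With $t$ a formal variable satisfying $t^5=0$, put
\begin{equation}\label{eq:sphere}
  \n=t\,\R^{n+1}\oplus t^2\mathfrak{so}(n+1)\oplus t^3\R^{n+1}\oplus t^4\mathfrak{so}(n+1).
\end{equation}
Let $\cK$ be the space of Killing forms on the unit sphere $S^n$, and set
\[
  \phi(x)=\exp(tx),\qquad
  \mu(v)(t\eta+t^2A+t^3\zeta+t^4B)=\ip{x\wedge v,\tfrac52A+6B}.
\]
Since $[x,v]=x\wedge v$ and $[x,x\wedge v]=-v$ for $v\in T_xS^n$, we find
\begin{gather*}
  \theta(v)=\bigl(t-\tfrac16t^3\bigr)v+\bigl(-\tfrac12t^2+\tfrac1{24}t^4\bigr)x\wedge v,\\
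  p(v)(t\eta+t^2A+t^3\zeta+t^4B)=\ip{v,\tfrac32\eta+6\zeta}+\ip{x\wedge v,-\tfrac12A+6B}.
\end{gather*}
Hence $k_T(v,w)=\frac12\ip{v,w}+\frac12\ip{x\wedge v,x'\wedge w}$, and Lemma~\ref{lem:linear} applies. So the unit sphere is totally geodesic in a group of dimension $(n+1)(n+2)$. For $n=1$, the algebra \eqref{eq:sphere} and the curve $\phi$ are those of \cite{Wheeler}.

No such formula is apparent for a general homogeneous metric, so we assemble the triple from pieces. Under direct products of triples, kernels add and spans add. Multiplying $\mu$ by a constant multiplies the kernel by that constant and does not enlarge the span. The difficulty is that a triple added to correct the kernel also enlarges the span, and the kernel must then be positive on the larger space. Lemma~\ref{lem:amplify} below is what makes this process stop.

\section{The construction}\label{sec:construction}

In this section $\Sigma\subset\R^r$ is a compact nonsingular real algebraic set. Thus $\Sigma$ is a submanifold, and is the common zero set of finitely many polynomials $P_j$ whose gradients span the normal space at every point. A function or tensor field on $\Sigma$ is \emph{regular} if its coefficients in the coordinates $x_1,\dots,x_r$ can be taken to be quotients of polynomials whose denominators have no zeros on $\Sigma$. See \cite{BCR} for background.

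\begin{proposition}\label{prop:main}
Let $J_a$, $\xi^a$ be finitely many regular $1$-forms on $\Sigma$, and let $e=(e_1,\dots,e_m)$ be a regular $\R^m$-valued $1$-form. Assume that $g=\sum e_i^2$ is a Riemannian metric, with Levi-Civita connection $\nabla$, and that for all $x\in\Sigma$ and $u,v,w\in T_x\Sigma$,
\begin{align}
  \sum_aJ_a(v)\,\xi^a(w)&=g(v,w),\label{eq:C1}\\
  \sum_a\xi^a(u)\,(\nabla_wJ_a)(v)&=\ip{(\nabla_ue)(v),e(w)}.\label{eq:C2}
\end{align}
Then $(\Sigma,g)$ embeds isometrically in a simply connected nilpotent Lie group with a left-invariant metric, in such a way that every right-invariant vector field induces on $\Sigma$ a $1$-form in $\cK=\operatorname{span}\{J_a\}$. The Lie algebra has step at most four and a basis with rational structure constants.
\end{proposition}

We first choose an algebra of functions to work in. A regular matrix $H$ of constant rank has a regular Moore--Penrose inverse $H^+$. Indeed, write the characteristic polynomial of $HH^{\mathsf t}$ as $\lambda^j\chi(\lambda)$ with $\chi(0)$ nowhere zero. Then $H^+=H^{\mathsf t}\rho(HH^{\mathsf t})$, where $\lambda\rho(\lambda)=1-\chi(\lambda)/\chi(0)$. Applied to the matrix with columns $\grad P_j$, this shows that the projection onto $T\Sigma$ is regular. Applied to the matrix of $g$, extended by zero on the normal space, it shows that the dual metric is regular.

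Let $Q$ be a common denominator, without zeros on $\Sigma$, for these two inverses and for the forms $J_a,\xi^a,e_i$. Let $\cO$ be the algebra of functions on $\Sigma$ generated by $x_1,\dots,x_r$ and $1/Q$, and let $\Omega=\sum_i\cO\,dx_i$. Then $d\cO\subset\Omega$, and:
\begin{enumerate}
\item[(a)] $J_a,\xi^a,e_i\in\Omega$, and $g(\alpha,\alpha')\in\cO$ for all $\alpha,\alpha'\in\Omega$;
\item[(b)] every normal vector field with components in $\cO$ is an $\cO$-linear combination of the $\grad P_j$.
\end{enumerate}
Since $\alpha=\sum_ig(\alpha,e_i)e_i$, the $e_i$ generate $\Omega$ over $\cO$.

The algebra $\cO$ consists of the polynomial functions on the compact algebraic set $\{(x,1/Q(x)):x\in\Sigma\}$. By Schm\"udgen's theorem \cite{Schmuedgen}, a strictly positive polynomial function on a compact real algebraic set is a sum of squares of polynomial functions. For a large constant $C$ we may therefore write $C-1-|x|^2-Q^{-2}=\sum\sigma_j^2$ with $\sigma_j\in\cO$. Put
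\[
  z=C^{-1/2}(1,x_1,\dots,x_r,1/Q,\sigma_1,\sigma_2,\dots).
\]
Then $|z^{\otimes d}|=1$ for all $d\geq0$. The components of $z^{\otimes d}$ span the space $\cO_d$ of polynomials of degree at most $d$ in $z$, and the spaces $\cO_d$ increase to $\cO$.

For $f\in\cO$, write $f$ and $f'$ for the functions $f(x)$ and $f(x')$ on $\Sigma\times\Sigma$, and put $\Delta f=f-f'$.

\begin{lemma}\label{lem:diag}
If $c\in\cO\otimes\cO$ and its first derivatives vanish along the diagonal, then $c$ is a real linear combination of products $\Delta f_1\Delta f_2$ and $\Delta f_1\Delta f_2\Delta f_3$ with $f_i\in\cO$.
\end{lemma}

\begin{proof}
Let $\cI\subset\cO\otimes\cO$ be the ideal of functions vanishing on the diagonal. Because $fh'=fh-f\Delta h$, it is spanned over $\R$ by the functions $f\Delta h$. The identity
\begin{equation}\label{eq:leibniz}
  \Delta(fh)=f\Delta h+h\Delta f-\Delta f\Delta h
\end{equation}
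shows that $\Delta$ is a derivation modulo $\cI^2$. Hence $c\equiv\sum c_i\Delta x_i$ modulo $\cI^2$ for some $c_i\in\cO$. The first derivatives of $c$ vanish on the diagonal, so $\sum c_i\,dx_i=0$ on $\Sigma$. By (b), $(c_i)=\sum_ju_j\grad P_j$ with $u_j\in\cO$, and so $c\equiv\sum_ju_j\Delta P_j=0$. Thus $c\in\cI^2$. Finally, $\cI^2$ is spanned by the functions $f\Delta f_1\Delta f_2$, and \eqref{eq:leibniz} gives
\[
  2f\Delta f_1\Delta f_2=\Delta(ff_1)\Delta f_2+\Delta(ff_2)\Delta f_1-\Delta(f_1f_2)\Delta f+\Delta f\Delta f_1\Delta f_2.\qedhere
\]
\end{proof}

Call a triple \emph{admissible} if its span lies in $\Omega$ and its Lie algebra has step at most four and a basis with rational structure constants. The kernels of admissible triples form a linear subspace $\cR$ of $\Omega\otimes\Omega$. Put $k_e=\sum_ie_i\otimes e_i$. The next lemma realizes this kernel, with no control on the span.

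\begin{lemma}\label{lem:realize}
If $e$ has components in $\Omega$, $\sum e_i^2=g$, and \eqref{eq:C2} holds, then $k_e\in\cR$.
\end{lemma}

\begin{proof}
Let $j\in\{1,2,3\}$. Let $\mathfrak a=\R[\epsilon_1,\dots,\epsilon_j]/(\epsilon_1^2,\dots,\epsilon_j^2)$, regarded as an abelian Lie algebra, and let the abelian algebra $\mathfrak v=\operatorname{span}\{\epsilon_1,\dots,\epsilon_j\}$ act on it by multiplication. Then $\n=\mathfrak v\ltimes\mathfrak a$ has step $j+1$. Let $\lambda\in\n^*$ send $(\eta,\zeta)$ to the coefficient of $\epsilon_1\cdots\epsilon_j$ in $\zeta$. Given $J\in\cK$ and $b,f_1,\dots,f_j\in\cO$, put $f=\sum f_i\epsilon_i$ and
\[
  \phi=\exp(0,b)\exp(f,0),\qquad\mu=J\lambda .
\]
With $\mathrm e^f=\prod(1+f_i\epsilon_i)$, we have $\theta=(df,\mathrm e^{-f}db)$ and $\Ad(\phi)(\eta,\zeta)=(\eta,\mathrm e^f\zeta-b\eta)$. This triple is admissible, and its kernel is
\begin{align}
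  &\Delta f_1\,J\otimes db-(bJ)\otimes df_1&&\text{if }j=1,\label{eq:heis}\\
  &\Delta f_1\cdots\Delta f_j\,J\otimes db&&\text{if }j=2,3.\label{eq:higher}
\end{align}

We claim that $\cR$ contains every $k\in\Omega\otimes\Omega$ that vanishes along the diagonal together with its first derivatives. Let $\sharp$ denote duality with respect to $g$. By \eqref{eq:C1},
\[
  k=\sum_{a,i}k\bigl((\xi^a)^\sharp,e_i^\sharp\bigr)\,J_a\otimes e_i .
\]
The coefficients lie in $\cO\otimes\cO$ by (a). Expanding the $e_i$ in the $dx_l$, we get $k=\sum c_{al}\,J_a\otimes dx_l$, where each $c_{al}$ satisfies the hypothesis of Lemma~\ref{lem:diag}. The claim now follows from \eqref{eq:higher}.

It remains to find an element of $\cR$ with the same $1$-jet as $k_e$ along the diagonal. Write $\xi^a=\sum_lb_{al}\,df_{al}$ with $b_{al},f_{al}\in\cO$. By \eqref{eq:heis}, $\cR$ contains
\[
  k_1=\sum_{a,l}\bigl((b_{al}J_a)\otimes df_{al}-\Delta f_{al}\,J_a\otimes db_{al}\bigr).
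\]
On the diagonal, $k_1=g=k_e$ by \eqref{eq:C1}. At a point of the diagonal, the covariant derivative of $k_1$ in the first variable, in the direction $u$ and evaluated on $(v,w)$, is
\[
  \sum_a\Bigl((\nabla_uJ_a)(v)\,\xi^a(w)+J_a(v)\bigl((\nabla_u\xi^a)(w)-(\nabla_w\xi^a)(u)\bigr)\Bigr).
\]
Differentiating \eqref{eq:C1} shows that the first two terms cancel and that the third equals $\sum_a\xi^a(u)(\nabla_wJ_a)(v)$. By \eqref{eq:C2} this is the corresponding derivative of $k_e$. These directions and the tangent space of the diagonal together span the tangent space of $\Sigma\times\Sigma$. So the claim applies to $k_e-k_1$.
\end{proof}

The next lemma supplies positivity on arbitrarily large spaces of forms, at the cost of an error that does not grow with them. For its statement, note that $g$, \eqref{eq:C1} and \eqref{eq:C2} are unaffected when $e$ is replaced by $y\otimes e$ with $|y|=1$, because $\ip{y,dy}=0$. Let $\cE$ denote the real span of the components of $e$.

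\begin{lemma}\label{lem:amplify}
After replacing $e$ by $z^{\otimes d_0}\otimes e$ for a sufficiently large $d_0$, the following holds. There are a kernel $k_0$, a finite-dimensional space $S_0\subset\Omega$, and admissible triples $T_d$ for $d\geq0$, such that for all $d$
\[
  k_{T_d}=\ip{z,z'}^d\,k_e+k_0,\qquad S(T_d)\subset S_0+\cO_d\,\cE .
\]
\end{lemma}

\begin{proof}
For $f,h\in\cO$ we have $2f\,dh=(f\,dh-h\,df)+(1\,d(fh)-fh\,d1)$. Hence there are a vector space $E=\R^{1+q}$, a map $\psi=(1,\psi_1,\dots,\psi_q)\colon\Sigma\to E$ with components in $\cO$, and constant alternating forms $\omega^a$ on $E$, such that $\omega^a(\psi,d\psi)=\xi^a$. Put $\omega=\sum_aJ_a\omega^a$, and let $\beta=\omega(\psi,\cdot\,)$, an $E^*$-valued $1$-form. By \eqref{eq:C1},
\[
  \beta(v)(d\psi(w))=g(v,w),\qquad\beta(v)(\psi)=0.
\]
Neither $\psi$ nor $\beta$ involves $e$. Since the $e_i$ generate $\Omega$ over $\cO$, we can choose $d_0$ so that, after the replacement,
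\begin{equation}\label{eq:inE}
  \text{the components of $d\psi$, $\beta$ and $\psi\otimes dz$ lie in $\cE$.}
\end{equation}
We continue to write $m$ for the number of components of $e$.

For $\eta\in E$, let $\eta_0$ be its initial coordinate, and let $\beta^\sharp\eta$ be the vector field dual to the $1$-form $\beta(\cdot)(\eta)$. Define maps $A\colon E\to\R^m\oplus\R$ and $B\colon\R^m\oplus\R\to E$, depending on the point of $\Sigma$, by
\[
  A\eta=\bigl(e(\beta^\sharp\eta),\eta_0\bigr),\qquad
  B(\zeta,c)=d\psi\Bigl(\sum_i\zeta_ie_i^\sharp\Bigr)+c\,\psi .
\]
Their entries lie in $\cO$ by (a), and
\begin{equation}\label{eq:AB}
\begin{gathered}
  A\,d\psi=(e,0),\qquad A\psi=(0,1),\qquad BA\,d\psi=d\psi,\qquad BA\psi=\psi,\\
  \beta(v)\bigl(B(\zeta,c)\bigr)=\ip{e(v),\zeta}.
\end{gathered}
\end{equation}

Let $V=V_1\oplus V_2\oplus V_3$ be the graded space with $V_1=E$, $V_2=\R^m\oplus\R$ and $V_3=E$. Let $\mathfrak u$ be the Lie algebra of endomorphisms of $V$ that strictly raise degree, and let $\mathfrak z$ be the quotient of $\Lambda^2V$ by its part of degree at least five. Put $y=z^{\otimes d}$, with values in $\R^l$ say, and define
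\[
  \n=\mathfrak u\ltimes\bigl((V\otimes\R^l)\oplus\mathfrak z\bigr),\qquad
  [\eta\otimes\nu,\tilde\eta\otimes\tilde\nu]=\ip{\nu,\tilde\nu}\,\eta\wedge\tilde\eta .
\]
Here $\mathfrak z$ is central in the ideal $(V\otimes\R^l)\oplus\mathfrak z$, and $\mathfrak u$ acts on this ideal by derivations through its action on $V$. The algebra $\n$ is graded in degrees $1$ to $4$ and has integer structure constants.

Regard $\psi$ as $V_1$-valued, $A$ as a map $V_1\to V_2$, and $B$ as a map $V_2\to V_3$. Then $s=1+A+B$ takes values in $\exp\mathfrak u$, and $s^{-1}=1-A-B+BA$. Define the triple $T_d$ by
\[
  \phi=\exp(Y)\,s,\qquad Y=\psi\otimes y,
\]
and by letting $\mu$ vanish on $\mathfrak u\oplus(V\otimes\R^l)$, with
\[
  \mu(\eta\wedge\tilde\eta)=\omega(\eta_1,\tilde\eta_1)-\omega(\eta_1,\tilde\eta_3)-\omega(\eta_3,\tilde\eta_1).
\]
This expression is alternating and vanishes in degrees at least five, so it is well defined on $\mathfrak z$. Note that $\mu(\psi\wedge\eta)=\beta(\eta_1-\eta_3)$.

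We have $\theta=s^{-1}ds+s^{-1}\bigl(dY-\frac12[Y,dY]\bigr)$, and $[Y,dY]=\psi\wedge d\psi$ because $|y|=1$. So the parts of $\theta$ in $\mathfrak u$ and $\mathfrak z$ are
\[
  s^{-1}ds\qquad\text{and}\qquad-\tfrac12s^{-1}(\psi\wedge d\psi).
\]
For $U\in\mathfrak u$ and $Z\in\mathfrak z$, again because $|y|=1$,
\[
  p(U)=-\tfrac12\mu(\psi\wedge sUs^{-1}\psi),\qquad p(Z)=\mu(sZ).
\]
These four expressions do not involve $y$. Let $S_0\subset\Omega$ be the span of their components, and let $k_0$ be their contribution to the kernel.

By \eqref{eq:AB}, the part of $\theta$ in $V\otimes\R^l$ is
\begin{equation}\label{eq:thetamid}
  \bigl(d\psi,-(e,0),d\psi\bigr)\otimes y+\bigl(\psi,-(0,1),\psi\bigr)\otimes dy .
\end{equation}
For $\eta=(\eta_1,(\zeta,c),\eta_3)\in V$ and $\nu\in\R^l$,
\begin{equation}\label{eq:pmid}
  p(\eta\otimes\nu)=\ip{y,\nu}\,\mu(\psi\wedge s\eta)
  =\ip{y,\nu}\bigl(\beta(\eta_1-\eta_3)-\ip{e,\zeta}\bigr).
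\end{equation}
Pair \eqref{eq:pmid} at $x$ with \eqref{eq:thetamid} at $x'$. The first summand of \eqref{eq:thetamid} contributes $\ip{y,y'}k_e=\ip{z,z'}^dk_e$, and the second contributes zero. This is the required formula for the kernel. For $d\geq1$ the components of $dy$ are sums of products of elements of $\cO_{d-1}$ with components of $dz$, and for $d=0$ they vanish. So by \eqref{eq:inE}, all components of \eqref{eq:thetamid} and \eqref{eq:pmid} lie in $\cO_d\,\cE$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Replace $e$ as in Lemma~\ref{lem:amplify}. Then use Lemma~\ref{lem:realize} to choose an admissible triple $T_*$ with kernel $k_e$. Let $\bar T_0$ be $T_0$ with $\mu$ replaced by $-\mu$. Let $T_\iota$ consist of the abelian algebra $\R^r$, the inclusion $\Sigma\subset\R^r$, and $\mu=0$. The space
\[
  S_0+S(\bar T_0)+S(T_*)+S(T_\iota)\subset\Omega
\]
is finite-dimensional and independent of $d$, so it lies in $\cO_d\,\cE$ for some $d$. For this $d$, the product $T=T_d\times\bar T_0\times T_*\times T_\iota$ satisfies $S(T)\subset\cO_d\,\cE$. With $y=z^{\otimes d}$, its kernel is
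\[
  k_T=\bigl(\ip{y,y'}k_e+k_0\bigr)-(k_e+k_0)+k_e=\sum_{i,j}(y_je_i)\otimes(y_je_i).
\]
The forms $y_je_i$ span $\cO_d\,\cE$, and their squares sum to $g$. Lemma~\ref{lem:linear} gives the metric. The map $\phi$ is an embedding because of the factor $T_\iota$.
\end{proof}

\section{The embeddings}\label{sec:embeddings}

By \eqref{eq:II}, it remains to satisfy \eqref{eq:C1} and \eqref{eq:C2} with Killing forms $J_a$ for Theorem~\ref{thm:tg}, and with coclosed forms $J_a$ for Theorem~\ref{thm:min}. Condition \eqref{eq:C2} prescribes the connection that $e$ induces on $T\Sigma$. In the homogeneous case we therefore need an equivariant counterpart of the universal connection theorem of Narasimhan and Ramanan \cite{NR}. We obtain it by a convexity argument in the spirit of Moore's equivariant embedding theorem \cite{Moore}.

\begin{proof}[Proof of Theorem~\ref{thm:tg}]
Only (i)$\Rightarrow$(iii) is left. Let $K$ be the isometry group of $(\Sigma,g)$. It is compact and transitive, so by \cite{Mostow} we may identify $\Sigma$ with an orbit in an orthogonal representation $\R^r$ of $K$. Invariant polynomials separate the orbits of a compact group, so $\Sigma$ is an algebraic set. It has a nonsingular point, and is therefore nonsingular everywhere.

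Polynomials are dense in $C(\Sigma)$ and form a $K$-invariant subspace, and the isotypic components of $C(\Sigma)$ are finite-dimensional. Hence every function whose $K$-translates span a finite-dimensional space is a polynomial. The same holds for $1$-forms, which we may regard as $\R^r$-valued functions.

Let $X_a$ be a basis of the Killing fields, and let $J_a=g(X_a,\cdot\,)$. Fix an $\Ad(K)$-invariant inner product on the Killing fields. For $u\in T_x\Sigma$, let $\sum_a\xi^a(u)X_a$ be the Killing field of least norm with value $u$ at $x$. This assignment is linear and equivariant. So the $J_a$ and $\xi^a$ are polynomial, and \eqref{eq:C1} holds. The tensor
\[
  L(u;v,w)=\sum_a\xi^a(u)(\nabla_wJ_a)(v)
\]
is $K$-invariant and skew in $v,w$. We must find a polynomial $e$ with $\sum e_i^2=g$ and $\ip{(\nabla_ue)(v),e(w)}=L(u;v,w)$.

Let $\mathcal V$ be the finite-dimensional space of $K$-invariant sections of
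\[
  S^2T^*\Sigma\oplus(T^*\Sigma\otimes\Lambda^2T^*\Sigma),
\]
with the $L^2$ inner product. For a polynomial $1$-form $\alpha$, let $(h_\alpha,L_\alpha)\in\mathcal V$ be the average over $K$ of the pair of tensors
\[
  \alpha(v)\alpha(w),\qquad
  \tfrac12\bigl((\nabla_u\alpha)(v)\alpha(w)-(\nabla_u\alpha)(w)\alpha(v)\bigr).
\]
Let $\mathcal C\subset\mathcal V$ be the convex cone of finite sums of such pairs.

It suffices to show that $(g,L)\in\mathcal C$. Indeed, the translates of $\alpha$ span a finite-dimensional space of polynomial forms, so the kernel $\int_K\sigma^*\alpha\otimes\sigma^*\alpha\,d\sigma$ is a finite sum $\sum e_i\otimes e_i$ with $e_i$ polynomial. Thus $(g,L)\in\mathcal C$ yields a polynomial $e$ such that $\sum e_i^2=g$ and the part of $\ip{(\nabla_ue)(v),e(w)}$ skew in $v,w$ is $L$. The symmetric part is $\frac12\nabla_ug=0$.

Suppose that $(g,L)\notin\mathcal C$. Then some nonzero $(h^*,L^*)\in\mathcal V$ has nonnegative inner product with all of $\mathcal C$ and nonpositive inner product with $(g,L)$. Identify vectors and covectors using $g$. As $h^*$ and $L^*$ are invariant,
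\begin{equation}\label{eq:dual}
  \int_\Sigma\bigl(h^*(\alpha,\alpha)+\ip{L^*,\nabla\alpha\otimes\alpha}\bigr)\geq0
\end{equation}
for all polynomial $\alpha$, and hence, by $C^1$-approximation, for all smooth $\alpha$. Take $\alpha=\cos(tf)\alpha_1+\sin(tf)\alpha_2$, where the function $f$ and the forms $\alpha_1,\alpha_2$ are arbitrary. The left side of \eqref{eq:dual} is then
\[
  t\int_\Sigma L^*(df;\alpha_2,\alpha_1)+O(1)\qquad(t\to\pm\infty).
\]
This forces $L^*=0$. Now \eqref{eq:dual} says that $h^*$ is positive semidefinite. It is nonzero, so the inner product of $(h^*,0)$ with $(g,L)$ is $\int_\Sigma\tr h^*>0$, a contradiction.

Proposition~\ref{prop:main} therefore applies with $\cK$ the space of Killing forms. By \eqref{eq:II}, the resulting embedding is totally geodesic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
By the Nash--Tognoli theorem \cite[Chapter~14]{BCR}, every closed smooth manifold is diffeomorphic to a nonsingular real algebraic set, so we may take $\Sigma$ to be one. Any Riemannian metric is a finite sum of squares of smooth $1$-forms, and these can be approximated in $C^\infty$ by polynomial forms. It thus suffices to treat a metric $g=\sum e_i^2$ with the $e_i$ regular. The dual metric is regular, so $\nabla$ and the codifferential $\delta$ preserve regularity.

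Fix $x\in\Sigma$. We claim that the pairs $(J,\nabla J)_x$, where $J=\delta\tau$ and $\tau$ is a polynomial $2$-form, fill out the subspace of $T_x^*\Sigma\oplus(T_x^*\Sigma\otimes T_x^*\Sigma)$ on which the second component is trace free. Given an element of this subspace, choose local coordinates in which the volume density is constant, and take the affine vector field with the corresponding $1$-jet at $x$. Its divergence is constant and vanishes at $x$. Since $\dim\Sigma\geq2$, the Poincar\'e lemma writes its dual form near $x$ as $\delta\tau$ for a smooth $2$-form $\tau$. Replacing $\tau$ by a polynomial $2$-form with the same $2$-jet at $x$ proves the claim.

By compactness, finitely many regular coclosed forms $J_a$ have $1$-jets spanning this subspace at every point. The map $(c^a)\mapsto\sum_ac^a(J_a,\nabla J_a)$ is then given by a regular matrix $H$ of constant rank. The tensor $\ip{(\nabla_ue)(v),e(w)}$ is skew in $v,w$ because $\nabla g=0$, so it is trace free in these variables. Hence the pair
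\[
  \bigl(g(u,\cdot\,),\ (w,v)\mapsto\ip{(\nabla_ue)(v),e(w)}\bigr)
\]
lies in the image of $H$. Let $(\xi^a(u))$ be its image under $H^+$. The forms $\xi^a$ are regular and satisfy \eqref{eq:C1} and \eqref{eq:C2}. By the trace of \eqref{eq:II}, the embedding of Proposition~\ref{prop:main} is minimal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nil}]
The algebras in Proposition~\ref{prop:main} and in \eqref{eq:sphere} have rational structure constants, so by Mal'cev's criterion $N$ has a cocompact lattice $\Gamma$. The compact set $\phi(\Sigma)\phi(\Sigma)^{-1}$ contains finitely many elements of $\Gamma$. Finitely generated nilpotent groups are residually finite, so after passing to a subgroup of finite index it contains only the identity. The local isometry $N\to\Gamma\backslash N$ is then injective on $\phi(\Sigma)$.
\end{proof}

\section{The injectivity radius}\label{sec:inj}

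\begin{proof}[Proof of Proposition~\ref{prop:inj}]
Let $\gamma\colon[0,\ell]\to M$ be a geodesic loop. For every Killing field $X$ the function $\ip{X,\gamma'}$ is constant, so $\gamma'(\ell)=\gamma'(0)$ and $\gamma$ is a closed geodesic. We show that $\gamma(\ell)$ is conjugate to $\gamma(0)$ along $\gamma$.

Suppose not. Let $G$ be the identity component of the isometry group, and let $H$ be the stabilizer of $\gamma(0)$. Then $H$ is connected, because $M$ is simply connected. A Killing field in the Lie algebra of $H$ restricts to a Jacobi field vanishing at $0$ and $\ell$, so it vanishes along $\gamma$. Thus $H$ fixes $\gamma'(0)$, which extends to a $G$-invariant vector field $W$ on $M$.

Choose a Killing field $X$ with $X(\gamma(0))=\gamma'(0)$. The Jacobi field $X-\gamma'$ vanishes at $0$ and $\ell$, hence identically. So $\gamma(t)=\exp(tX)\gamma(0)$, and $\gamma$ is an integral curve of $W$. By homogeneity, all integral curves of $W$ are closed with the same least period. This gives a free circle action on $\R^n$, and in particular a free involution. Its quotient would be a finite-dimensional $K(\mathbb Z/2,1)$, which is impossible.

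Every geodesic loop is therefore at least as long as the conjugate radius. By Klingenberg's lemma, the injectivity radius is the smaller of the conjugate radius and half the length of the shortest geodesic loop. This proves the first assertion, and the second follows from Rauch's comparison theorem.
\end{proof}

We do not know whether the factor $\frac12$ in Proposition~\ref{prop:inj} can be removed.

\begin{thebibliography}{99}

\bibitem{Berichon}
R.~Berichon, \emph{Closed geodesics on Euclidean homogeneous spaces}, AMSI Vacation Research Scholarship report, University of Queensland, 2019.

\bibitem{BCR}
J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Ergeb. Math. Grenzgeb. (3) 36, Springer, 1998.

\bibitem{BL}
C.~B\"ohm and R.~A.~Lafuente, \emph{Immortal homogeneous Ricci flows}, Invent. Math. 212 (2018), 461--529.

\bibitem{CHGN}
G.~Cairns, A.~Hini\'c Gali\'c and Y.~Nikolayevsky, \emph{Totally geodesic subalgebras of nilpotent Lie algebras}, arXiv:1112.1288.

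\bibitem{CHN}
J.~Cheeger, R.~Haslhofer and A.~Naber, \emph{Quantitative stratification and the regularity of harmonic map flow}, arXiv:1308.2514.

\bibitem{Eberlein}
P.~Eberlein, \emph{Geometry of $2$-step nilpotent groups with a left invariant metric.~II}, Trans. Amer. Math. Soc. 343 (1994), 805--828.

\bibitem{LLP}
A.~Le~Brigant, L.~Lichtenfelz and S.~C.~Preston, \emph{Conjugate points on Lie groups with left-invariant metrics}, arXiv:2408.03854.

\bibitem{LP}
E.~Le~Donne and N.~Paddeu, \emph{Escape from compact sets of normal curves in Carnot groups}, arXiv:2304.03205.

\bibitem{Moore}
J.~D.~Moore, \emph{Equivariant embeddings of Riemannian homogeneous spaces}, Indiana Univ. Math. J. 25 (1976), 271--279.

\bibitem{Mostow}
G.~D.~Mostow, \emph{Equivariant embeddings in Euclidean space}, Ann. of Math. (2) 65 (1957), 432--446.

\bibitem{NR}
M.~S.~Narasimhan and S.~Ramanan, \emph{Existence of universal connections}, Amer. J. Math. 83 (1961), 563--572.

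\bibitem{Schmuedgen}
K.~Schm\"udgen, \emph{The $K$-moment problem for compact semi-algebraic sets}, Math. Ann. 289 (1991), 203--206.

\bibitem{Wheeler}
G.~Wheeler, \emph{A simply connected nilpotent Lie group with a closed geodesic}, arXiv:2607.04678.

\end{thebibliography}

\end{document}
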